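\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theo}[prop]{Theorem}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem{rmq}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\n}{\nabla}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ve}{\varepsilon}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\dv}{\operatorname{div}}

\title{On the stability of magnetic droplets for the three dimensional Landau--Lifshitz equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The undamped Landau--Lifshitz equation with an easy axis has on $\R^3$ a family of precessing solitons, the magnetic droplets of Ivanov and Kosevich. They are expected to be stable when their magnon number decreases with the frequency. The equation is energy supercritical, so the conservation laws alone do not prevent nearby solutions from blowing up. We prove that under this slope condition, small smooth localized perturbations generate global solutions that stay close to the orbit of the droplet in $H^1\cap C^k$. No symmetry and no spectral assumption is required.
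\\
We also prove instability when the slope has the opposite sign. This decides stability for all but finitely many frequencies.
\end{abstract}

\section{Introduction}
The magnetization $m:\R\times\R^3\to\mathbb S^2$ of a ferromagnet with easy axis $e_3$ obeys the Landau--Lifshitz equation
\begin{equation}\label{LL}
\partial_tm=m\times(\Delta m+m_3e_3),\qquad m|_{t=0}=m_0 .
\end{equation}
Without the term $m_3e_3$ this is the Schr\"odinger map equation. For maps that tend to $e_3$ at infinity, the energy and the magnon number are
\[
E(m)=\frac12\int|\n m|^2+1-m_3^2\,dx,\qquad \cN(m)=\int 1-m_3\,dx=\frac12\|m-e_3\|_2^2 .
\]
We use the local theory in the following form, which is a special case of a theorem of de Laire and Gravejat.
\begin{theo}[\cite{dLG}]\label{locWP}
Let $s\geq3$ be an integer and $m_0-e_3\in H^s(\R^3)$, $|m_0|=1$. Equation \eqref{LL} has a unique maximal solution with $m-e_3\in L^\infty_{loc}([0,T^*),H^s)$. Its energy is conserved, and if $T^*<\infty$ then $\int_0^{T^*}\|\n m\|_\infty^2dt=\infty$.
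\end{theo}
The magnon number is conserved too, because
\begin{equation}\label{current}
\partial_tm_3=\dv(m_1\n m_2-m_2\n m_1).
\end{equation}
Let $\mathcal R_\alpha$ be the rotation of angle $\alpha$ around $e_3$. The droplets \cite{IK,KIK} are the solutions $\mathcal R_{-\omega t}Q_\omega$, $0<\omega<1$, where $Q_\omega=(\sin\theta_\omega,0,\cos\theta_\omega)$ and $\theta_\omega$ is the radial solution of
\begin{equation}\label{profile}
-\Delta\theta+\sin\theta\cos\theta=\omega\sin\theta,\qquad 0<\theta<\pi,\qquad \theta(\infty)=0 .
\end{equation}
We write $\cN(\omega)=\cN(Q_\omega)$. From energy considerations, the physics literature predicts that a droplet is stable when $\cN'(\omega)<0$ and unstable when $\cN'(\omega)>0$, see \cite{KIK}. We prove this prediction. Precise statements are given in theorems \ref{thstab} and \ref{thinstab}.
\begin{theo}\label{maintheo}
If $\cN'(\omega)<0$, every solution of \eqref{LL} whose initial data is a small, smooth and localized perturbation of $Q_\omega$ is global. Up to translations and rotations around $e_3$, it remains close to $Q_\omega$ in $H^1\cap C^k$ for all times. If $\cN'(\omega)>0$, the droplet is orbitally unstable in $H^1$.

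The first case holds for $\omega$ close to $0$, the second for $\omega$ close to $1$, and $\cN'$ has finitely many zeros.
\end{theo}
We first review earlier work, then explain the argument.

\paragraph{The Cauchy problem}
For Schr\"odinger maps, global weak solutions and local smooth solutions go back to Sulem, Sulem and Bardos \cite{SSB}. The critical space is $\dot H^{d/2}$, and data that are small in this space give global solutions (Bejenaru, Ionescu, Kenig and Tataru \cite{BIKT}). Large solutions can blow up already in dimension two \cite{MRR}. In dimension three the energy is half a derivative below the critical level, and droplets are not small in the critical norm.

\paragraph{Solitons in dimensions one and two}
On the line the energy is subcritical and strong results are available, see for example \cite{dLG2} and the recent work of Ibrahim, Melcher and Shimizu on Bloch walls \cite{IMS}. The closest result to ours is due to Gustafson and Shatah \cite{GS}, who proved the existence of planar precessing solitons and their stability under equivariant perturbations. For a gauged planar model, again under equivariance, Jin, Seok and Yuan \cite{JSY} obtain orbital stability together with global existence. In the plane the energy is critical, so closeness in energy is a scale invariant piece of information. This is lost in dimension three.

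\paragraph{Solitons in dimension three}
Three dimensional droplets have been studied formally and numerically \cite{IK,KIK,IS}. We know of no earlier global existence result in their neighbourhood, even for radial data. The method of Weinstein \cite{W} and Grillakis, Shatah and Strauss \cite{GSS} controls the $H^1$ distance to the orbit only as long as the solution stays smooth. One could try to prove asymptotic stability instead. This requires information on the embedded eigenvalues and threshold resonances of the linearized operator, and a Fermi golden rule to damp its internal modes \cite{SW,Cu}. We are not aware of such information for droplets, and we do not use any.

\paragraph{A permanently forced dispersive equation}
A droplet avoids the south pole. In its neighbourhood we can therefore use the stereographic variable $z=e^{it}(m_1+im_2)/(1+m_3)$, which solves
\begin{equation}\label{NLS}
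i\partial_tz+\Delta z=F(z):=\frac{2\bar z}{1+|z|^2}\big(\n z\cdot\n z-z^2\big).
\end{equation}
The conservation laws bound $F(z)$ in $L^1$. We regard the core of the droplet, located near a point $X(t)$ of bounded speed, as a source that may never stop emitting. A wave of unit frequency observed at distance $r$ from the core was emitted at least a time $cr$ earlier. So we expect no decay in time, but a bound
\[
|z|\lesssim\int_{cr}^\infty\tau^{-3/2}d\tau\sim r^{-1/2}.
\]
The integrability of the dispersive decay is used in this way, to absorb a forcing that does not decay, in Audiard's lifespan estimate for capillary fluids with vorticity \cite{Au} (see also \cite{IL}). It is also behind Tao's asymptotic smoothing for bounded solutions of subcritical Schr\"odinger equations \cite{Tao}.

Here $F$ contains derivatives, and the loss cannot be compensated by a Sobolev estimate: the high norms of the emitted waves may accumulate without bound. We show instead that the solution is smooth in $L^\infty$ based norms, uniformly in time. To estimate the frequency $N$ we cut space at a distance $R$ from the core, with $R$ a very large power of $N$. Since $F$ is cubic, the sources outside the ball are small in a dual Strichartz norm. Inside the ball the coefficients of the linearized equation are roughly $1/r$, which is almost short range. Local smoothing and the escape of high frequencies then gain a small power of $R$, and we iterate this gain. The outcome is theorem \ref{thunif}, which improves a decay bound both in regularity and in rate, without any smallness assumption. Interpolation with the small $H^1$ distance closes the bootstrap.

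\paragraph{Organization of the article}
Section \ref{secnot} contains the notations and the facts we need on droplets. In section \ref{secenergy} we prove a local smoothing estimate and the coercivity of the action. The uniform bounds, which are the main new ingredient, are derived in section \ref{secunif}. Stability is proved in section \ref{secstab} and instability in section \ref{secinstab}. The elliptic equation \eqref{profile} is studied in appendix \ref{app}.

\section{Notations and functional spaces}\label{secnot}
\paragraph{Constants}
An integer $k\geq2$ is fixed throughout, and we set
\begin{equation}\label{param}
s=150k,\qquad\gamma=\frac1{3000k},\qquad J=\frac4\gamma,\qquad\delta=\frac\gamma{12},\qquad a=\frac12-\delta>0.49 .
\end{equation}
These values are not optimized. Implicit constants may depend on $k$, $\omega$ and the bounds $K,D$ introduced below. They never depend on time, on a frequency, or on the radius $R$.

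\paragraph{Functional spaces}
We write $\|\cdot\|_p$ for the $L^p(\R^3)$ norm, $\la\cdot,\cdot\ra$ for the $L^2$ product, $\la x\ra=(1+|x|^2)^{1/2}$, and
\[
|f|_{j,\sigma}=\sum_{|\beta|\leq j}\|\la x\ra^\sigma\partial^\beta f\|_\infty .
\]
On a unit cube we have the Gagliardo--Nirenberg inequalities
\begin{equation}\label{GN}
\|\n f\|_{L^4}^2\lesssim\|f\|_{L^2}\|f\|_{W^{2,\infty}},\qquad
\|f\|_{W^{j,\infty}}\lesssim\|f\|_{L^2}^{\frac2{2j+5}}\|f\|_{W^{j+1,\infty}}^{\frac{2j+3}{2j+5}},
\end{equation}
as well as $\|f\|_{W^{3,\infty}}^2\lesssim\|f\|_{L^2}\|f\|_{H^{10}}$. They imply, with $\kappa=4\delta/9$,
\begin{equation}\label{interp}
|f|_{3,1/2}\lesssim\|\la x\ra f\|_2+\|f\|_{H^{10}},\qquad |f|_{2,a}\lesssim\|f\|_2^{\kappa}\,|f|_{3,1/2}^{1-\kappa}.
\end{equation}
Initial data are taken in the sets
\[
\Sigma_D=\big\{m_0:\R^3\to\mathbb S^2,\ \|m_0-e_3\|_{H^s}+\|\la x\ra(m_0-e_3)\|_2\leq D\big\}.
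\]

\paragraph{Frequency localization}
The letters $N,M$ denote dyadic numbers $1,2,4,\dots$ The operators $P_N$, $P_{\leq M}$, $P_{>M}$ are the inhomogeneous Littlewood--Paley projectors. For $N\geq2$ the symbol of $P_N$ is supported in $N/2\leq|\xi|\leq2N$. Since $\la x\ra^\sigma\lesssim\la x'\ra^\sigma\la x-x'\ra^{|\sigma|}$, these operators are bounded on Lebesgue spaces with weight $\la x-x_0\ra^\sigma$, and Bernstein's inequalities hold there, uniformly in $x_0$.

\paragraph{Dispersive estimates}
We use the classical bounds, for $2\leq p\leq\infty$,
\begin{equation}\label{disp}
\|e^{i\tau\Delta}f\|_p\lesssim|\tau|^{-3(\frac12-\frac1p)}\|f\|_{p'},\qquad\|e^{i\tau\Delta}f\|_6\lesssim|\tau|^{-1}\|xf\|_2,
\end{equation}
and the Strichartz estimate in $L^{10/3}(\R\times\R^3)$. By non stationary phase, the kernel $K_N(\tau,x)$ of $e^{i\tau\Delta}P_N$ satisfies for every $n$
\begin{align}
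|K_N|&\lesssim N^3\la Nx\ra^{-n}&&\text{if }|x|\geq8N|\tau|,\label{fast}\\
|K_N|+|\n K_N|&\lesssim N^4\la N^2\tau\ra^{-n}&&\text{if }|x|\leq N|\tau|/2,\ N\geq2.\label{slow}
\end{align}

\paragraph{The droplets}
We drop the index $\omega$ and define
\[
L_+=-\Delta+\cos2\theta-\omega\cos\theta,\qquad L_-=-\Delta-\lambda,\qquad\lambda=|\n\theta|^2-\cos^2\theta+\omega\cos\theta .
\]
Both operators have essential spectrum $[1-\omega,\infty)$. The following proposition is proved in appendix \ref{app}.
\begin{prop}\label{propprofile}
For $0<\omega<1$, equation \eqref{profile} has a unique radial solution. It is smooth, decreasing, and decays exponentially with all its derivatives. Moreover:
\begin{enumerate}
\item $L_+$ has exactly one negative eigenvalue, which is simple, and its kernel is spanned by the $\partial_j\theta$. We have $L_-\geq0$, with kernel spanned by $\sin\theta$.
\item The map $\omega\mapsto\theta\in H^2$ is analytic, and
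\[
L_+\partial_\omega\theta=\sin\theta,\qquad\cN'(\omega)=\la\partial_\omega\theta,\sin\theta\ra,\qquad\la L_+(x\cdot\n\theta),x\cdot\n\theta\ra<0 .
\]
\item $\cN'<0$ near $0$, $\cN'>0$ near $1$, and $\cN'$ has finitely many zeros.
\end{enumerate}
\end{prop}

\paragraph{Reformulation near a droplet}
Let
\[
d(m)=\inf_{X,\alpha}\|m-\mathcal R_\alpha Q(\cdot-X)\|_{H^1}.
\]
Suppose that $d(m(t))$ is small enough on a time interval. By the implicit function theorem there are $C^1$ functions $X(t),\alpha(t)$ such that
\begin{equation}\label{modul}
\begin{gathered}
v(t):=\mathcal R_{-\alpha(t)}m(t,\cdot+X(t))-Q\quad\text{satisfies}\quad\|v\|_{H^1}\sim d(m),\\
\la v,\partial_jQ\ra=\la v,e_3\times Q\ra=0 .
\end{gathered}
\end{equation}
Equation \eqref{profile} is equivalent to $-\Delta Q-Q_3e_3+\omega e_3=\lambda Q$. Setting $\cL v=-\Delta v-v_3e_3-\lambda v$, we get from \eqref{LL}
\begin{equation}\label{eqv}
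\partial_tv=-(Q+v)\times\cL v+\dot X\cdot\n(Q+v)-(\dot\alpha+\omega)\,e_3\times(Q+v).
\end{equation}
Note that $v\times\Delta v=\sum\partial_j(v\times\partial_jv)$. Testing \eqref{eqv} against the four mutually orthogonal fields $\partial_jQ$, $e_3\times Q$ therefore gives
\begin{equation}\label{speed}
|\dot X|+|\dot\alpha+\omega|\lesssim\|v\|_{H^1}.
\end{equation}
Finally, let $e_\theta=(\cos\theta,0,-\sin\theta)=e_2\times Q$. Since $|Q+v|=1$, we can write
\begin{equation}\label{frame}
v=fe_\theta+ge_2-\tfrac12|v|^2Q,
\end{equation}
and the orthogonality conditions read $\la f,\partial_j\theta\ra=\la g,\sin\theta\ra=0$.

\section{Energy estimates}\label{secenergy}
\paragraph{Local smoothing along a curve}
Let $X(t)$ be a $C^1$ curve with $|\dot X|\leq K$, and let $R$ be a large number. We set
\[
y=x-X(t),\qquad w=\la y\ra^{-(1+\delta)/2},\qquad\Lambda=R^{3\delta}=R^{\gamma/4},
\]
\[
\|u\|_{S_N(I)}=\|u\|_{L^\infty(I,L^2)}+N^{1/2}\|wu\|_{L^2(I\times\R^3)} .
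\]
The next lemma is a variant of the local smoothing effect \cite{CS}. The real part of the first order coefficient is removed by a gauge, as in \cite{HO}.
\begin{lemma}\label{smoothing}
Let $I=[t_1,t_2]$, $|I|\leq R^2$ and $N\geq\Lambda^2$. Let $B=iA+2\n\ell+B'$, where $A$ and $\ell$ are real valued and
\begin{equation}\label{hypB}
|\ell|+|\n\ell|\lesssim1,\qquad|A|+|\n A|+|\n\ell|+|\n^2\ell|+|\partial_t\ell|+R|B'|\lesssim\Lambda w^2 .
\end{equation}
Assume that $u\in C(I,L^2)$ has Fourier support in $N/2\leq|\xi|\leq2N$ and solves $(i\partial_t+\Delta-B\cdot\n)u=G$. Then for $R$ large enough
\[
\|u\|_{S_N(I)}\lesssim\|u(t_1)\|_2+N^{-1/2}\|w^{-1}G\|_{L^2(I\times\R^3)} .
\]
\end{lemma}
\begin{proof}
Norms without index are in $L^2(I\times\R^3)$. Put $p=\|u\|_{L^\infty L^2}$ and $q=\|wu\|$, so that $\|w\n u\|\sim Nq$. The function $U=e^{-\ell}u$ solves
\[
(i\partial_t+\Delta)U=iA\cdot\n U+G',\qquad\|w^{-1}G'\|\lesssim\|w^{-1}G\|+\Lambda q+\Lambda R^{-1}Nq .
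\]
From $\frac d{dt}\|U\|_2^2=-\int\dv A\,|U|^2+2\im\int G'\bar U$ we get
\begin{equation}\label{mass}
p^2\lesssim\|u(t_1)\|_2^2+\Lambda q^2+q\|w^{-1}G'\| .
\end{equation}
Next let $\phi=2\la y\ra-\la y\ra^{1-\delta}$. It satisfies $|\n^j\phi|\lesssim\la y\ra^{1-j}$ and $\n^2\phi\geq\delta(1-\delta)w^2\,\mathrm{Id}$. The Morawetz identity reads
\begin{align*}
\frac d{dt}\im\int\bar U\,\n\phi\cdot\n U={}&2\int\n^2\phi(\n U,\n\bar U)-\frac12\int\Delta^2\phi\,|U|^2-\im\int\bar U\,\n^2\phi(\dot X,\n U)\\
&+\re\int\overline{(iA\cdot\n U+G')}\,(2\n\phi\cdot\n U+\Delta\phi\,U).
\end{align*}
The term containing $\dot X$ is bounded by $\int\n^2\phi(\n U,\n\bar U)+C\int\la y\ra^{-1}|U|^2$, and we have $\la y\ra^{-1}\leq\Lambda w^2+R^{-3}$. The term containing $A$ and two derivatives of $U$ is
\[
2\sum_{j,l}\int A_j\partial_l\phi\,\im(\partial_j\bar U\partial_lU)=\sum_{j,l}\int A_j\partial_l\phi\,\big(\partial_j\im(\bar U\partial_lU)-\partial_l\im(\bar U\partial_jU)\big).
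\]
After an integration by parts it is $O(\Lambda\int w^2|U||\n U|)$. Integrating the identity over $I$ we thus obtain
\[
N^2q^2\lesssim\|w\n U\|^2+q^2\lesssim Np^2+\Lambda Nq^2+Nq\|w^{-1}G'\| .
\]
Together with \eqref{mass} this gives
\[
p^2+Nq^2\lesssim\|u(t_1)\|_2^2+q\|w^{-1}G\|+\Big(\frac\Lambda N+\frac\Lambda R\Big)Nq^2 .
\]
The last term is absorbed for $R$ large, and the lemma follows.
\end{proof}
We combine the case $B=G=0$ with the dual Strichartz estimate and the Christ--Kiselev lemma \cite{CK}, which applies since $10/7<2$. For $N$ and $I\subset[0,\infty)$ as above, this yields
\begin{equation}\label{CK}
\Big\|\int_0^te^{i(t-t')\Delta}P_NG(t')\,dt'\Big\|_{S_N(I)}\lesssim\|G\|_{L^{10/7}([0,t_2]\times\R^3)} .
\end{equation}

\paragraph{Coercivity of the action}
The action $\mathcal S=E-\omega\cN$ is conserved. The equation for $Q$ and the relation $Q\cdot v=-|v|^2/2$ give the exact formula
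\begin{equation}\label{action}
\mathcal S(Q+v)-\mathcal S(Q)=\int\lambda\,Q\cdot v+\frac12\int|\n v|^2-v_3^2=\frac12\la\cL v,v\ra .
\end{equation}
The following argument is classical \cite{W,GSS}.
\begin{lemma}\label{coercive}
Let $\zeta\in H^2$ be real with $\la L_+\zeta,\zeta\ra<0$. There are $c,C>0$ such that, if $v$ is as in \eqref{modul}, \eqref{frame} and $\|v\|_\infty\leq c$, then
\[
c\|v\|_{H^1}^2\leq\mathcal S(m)-\mathcal S(Q)+C\la f,L_+\zeta\ra^2 .
\]
\end{lemma}
\begin{proof}
The quadratic form of $L_+$ is nonnegative on $(L_+\zeta)^\perp$, since otherwise it would be negative definite on a plane. If it vanishes at some $f_0\in(L_+\zeta)^\perp$, then $L_+f_0$ is a multiple of $L_+\zeta$. Testing with $\zeta$ shows that $L_+f_0=0$. The essential spectrum is bounded away from $0$, so the form is coercive in $H^1$ on the orthogonal complement of $L_+\zeta$ and the $\partial_j\theta$. Likewise $L_-$ is coercive on $(\sin\theta)^\perp$. Hence
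\[
\|f\|_{H^1}^2+\|g\|_{H^1}^2\lesssim\la L_+f,f\ra+\la L_-g,g\ra+C\la f,L_+\zeta\ra^2 .
\]
The last term of \eqref{frame} is $O(\|v\|_\infty\|v\|_{H^1})$ in $H^1$. A direct computation then gives
\[
\la\cL v,v\ra=\la L_+f,f\ra+\la L_-g,g\ra+O(\|v\|_\infty\|v\|_{H^1}^2),
\]
and we conclude with \eqref{action}.
\end{proof}

\section{Uniform bounds for localized solutions}\label{secunif}
This section makes no reference to droplets, and nothing in it is assumed small.
\begin{theo}\label{thunif}
Let $K\geq1$. Let $z\in L^\infty([0,T],H^s)$ solve \eqref{NLS} with $\|z_0\|_{H^s}+\|xz_0\|_2\leq K$. Assume that there is a $C^1$ curve $X$ such that for $0\leq t\leq T$
\begin{equation}\label{hyp}
|X(0)|+|\dot X(t)|+\|z(t)\|_{H^1}+|z(t,\cdot+X(t))|_{2,a}\leq K .
\end{equation}
Then $|z(t,\cdot+X(t))|_{k+1,1/2}\leq C(k,K)$ on $[0,T]$. The constant does not depend on $T$.
\end{theo}
We keep the notations $y,w,\Lambda$ and write $F$ for $F(z)$. The function $\mathbf e=|z|^2+|\n z|^2$ satisfies $\int\mathbf e\lesssim1$ and $\mathbf e\lesssim\la y\ra^{-2a}$, and we have $|F|\lesssim\la y\ra^{-a}\mathbf e$. Therefore, for $p\geq1$ and $\rho\geq1$,
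\begin{equation}\label{tail}
\|F\|_1\lesssim1,\qquad\int_{|y|\geq\rho}|F|^pdx\lesssim\rho^{-(3p-2)a}.
\end{equation}

\subsection{Preparation of the equation}
Let $\chi=\chi_0(y/R)$, where $\chi_0$ is smooth, equal to $1$ on the unit ball and supported in the ball of radius $2$. Define
\[
B=\chi\,\frac{4\bar z\n z}{1+|z|^2},\qquad A=\im B,\qquad\ell=\chi\log(1+|z|^2),\qquad B'=-2\log(1+|z|^2)\n\chi .
\]
Then $B=iA+2\n\ell+B'$. Equation \eqref{NLS} gives $|\partial_tz|\lesssim\la y\ra^{-a}$. Moreover
\begin{equation}\label{weights}
\la y\ra^{-2a}=\la y\ra^{3\delta}w^2\lesssim\Lambda w^2\qquad\text{for }|y|\leq3R .
\end{equation}
Hence \eqref{hypB} holds, and also $|B|+|\n B|\lesssim\Lambda w^2$.
\begin{lemma}\label{para}
Let $R$ be large, $N\geq R^{\gamma/J}M$, and $\varrho(t)=\|wP_{>M}z(t)\|_{L^2(|y|\leq3R)}$. Then $P_N(\chi F)=B\cdot\n P_Nz+G_N$, where at each time
\[
\|w^{-1}G_N\|_2\lesssim\Lambda\varrho+R^{-10},\qquad\|w^{-1}B\cdot\n P_Nz\|_2\lesssim\Lambda N\varrho+R^{-10}.
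\]
\end{lemma}
\begin{proof}
Set $z^-=P_{\leq M}z$ and $z^+=P_{>M}z$. Both obey the bounds \eqref{hyp} up to a constant, and $P_Nz=P_Nz^+$. We have $\n z\cdot\n z-\n z^-\cdot\n z^-=2\n z\cdot\n z^+-\n z^+\cdot\n z^+$, so
\[
\chi F=\chi F(z^-)+B\cdot\n z^++\chi H,\qquad|H|\lesssim\la y\ra^{-2a}|z^+|+\la y\ra^{-a}|\n z^+|^2 .
\]
Thus $G_N=P_N(\chi F(z^-))+P_N(\chi H)+[P_N,B\cdot\n]z^+$. We estimate the three terms in turn.

The function $\chi F(z^-)$ is supported in $|y|\leq2R$, and its derivatives of order $n$ are $O(M^n)$. Its contribution is $O(R^3(M/N)^n)$, which is $O(R^{-10})$ for $n$ large.

By the first inequality in \eqref{GN}, on each unit cube $\|H\|_{L^2}\lesssim\la y\ra^{-2a}\|z^+\|_{L^2}$. We sum over the cubes that meet the support of $\chi$ and use \eqref{weights}. This gives $\|w^{-1}\chi H\|_2\lesssim\Lambda\varrho$.

Let $k_N$ be the kernel of $P_N$. After an integration by parts, the commutator has kernel
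\[
(\n k_N)(x-x')\cdot(B(x')-B(x))-k_N(x-x')\dv B(x').
\]
It is $O(\Lambda w(x)w(x')N^3\la N(x-x')\ra^{-n})$ for every $n$. So the part of $z^+$ in $|y|\leq3R$ contributes $O(\Lambda\varrho)$. If $x'$ is outside this ball, the kernel vanishes unless $|x-x'|\geq R$. So the rest of $z^+$ contributes $O(R^{-10})$.

The operator $B\cdot\n P_N$ is treated like the commutator, with an extra factor $N$.
\end{proof}

\subsection{The high frequency estimate}
\begin{prop}\label{high}
Under the assumptions of theorem \ref{thunif}, $\|P_Nz(t)\|_\infty\lesssim N^{-32k}$ for all $N$ and all $t\in[0,T]$.
\end{prop}
We fix $t_0\in[0,T]$ and $R$ large. Let $T_1=R^{1.01}$ and $T_0=R^{1.02}\geq(J+1)T_1$. For $0\leq j\leq J+1$, let $M_j$ be the dyadic number in $[R^{\gamma(1+j/J)},2R^{\gamma(1+j/J)})$, and let $\varrho_j$ be the function $\varrho$ of lemma \ref{para} for $M=M_j$. We set
\[
I_j=[t_0-(J+1-j)T_1,t_0]\cap[0,T],\qquad \mathcal E_j=\|\varrho_j\|_{L^2(I_j)} .
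\]
Note that $\mathcal E_0\leq R$. We are going to show that $\mathcal E_{j+1}$ is much smaller than $\mathcal E_j$, up to a small error. Let $j\leq J$ and $N>M_{j+1}$. Then $N\geq R^\gamma\geq\Lambda^2$ and $N\geq R^{\gamma/J}M_j$, so lemmas \ref{smoothing} and \ref{para} apply.

\paragraph{The distant sources}
For $0\leq t'\leq t_0$ define
\[
F^\sharp(t')=\begin{cases}(1-\chi)F(t')&\text{if }t_0-t'\leq2T_0,\\ \mathbf 1_{|y|\geq t_0-t'}F(t')&\text{if }t_0-t'>2T_0,\end{cases}
\]
and let
\[
h(t)=e^{it\Delta}P_Nz_0-i\int_0^te^{i(t-t')\Delta}P_NF^\sharp dt' .
\]
We apply \eqref{tail} with $p=10/7$, for which $(3p-2)a>1.12$:
\[
\iint|F^\sharp|^{10/7}\lesssim T_0R^{-1.12}+\int_{T_0}^\infty\tau^{-1.12}d\tau\lesssim R^{-1/10}.
\]
Moreover $\|P_Nz_0\|_2\lesssim R^{-\gamma s}=R^{-1/20}$. By lemma \ref{smoothing} and \eqref{CK},
\begin{equation}\label{esth}
\|h\|_{S_N(I_0)}\lesssim R^{-1/20}.
\end{equation}

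\paragraph{The old sources}
We choose two times $t_1\leq t_2$ in $I_j$, independent of $N$, such that $I_{j+1}\subset[t_2,t_0]$ and
\begin{equation}\label{pigeon}
\|\varrho_j\|_{L^2([t_1,t_2])}\lesssim R^{-1/200}\mathcal E_j .
\end{equation}
If $0\in I_j$, we take $t_1=t_2=0$. Otherwise $I_j\setminus I_{j+1}$ has length $T_1$. By the pigeonhole principle it contains an interval $[t_1,t_2]$ of length $R$ for which \eqref{pigeon} holds.

For $t\in[t_1,t_0]$, Duhamel's formula reads $P_Nz=h+u+u_{old}$, with
\[
u=-i\int_{t_1}^te^{i(t-t')\Delta}P_N(\chi F)\,dt',\qquad u_{old}=-i\int_0^{t_1}e^{i(t-t')\Delta}P_N(F-F^\sharp)\,dt' .
\]
If $t_1=0$ then $u_{old}=0$. Otherwise let $t\in[t_2,t_0]$, $t'\leq t_1$ and $\tau=t-t'\geq R$. In both cases of the definition of $F^\sharp$, the function $(F-F^\sharp)(t')$ is supported within distance $2\tau$ of $X(t')$. A point of this support and a point of the ball $|x-X(t)|\leq3R$ are at distance at most $(5+K)\tau\leq N\tau/2$. By \eqref{slow} and $\|F\|_1\lesssim1$,
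\begin{equation}\label{estold}
|u_{old}|+|\n u_{old}|\lesssim(NR)^{-20}\qquad\text{for }t\in[t_2,t_0],\ |y|\leq3R .
\end{equation}

\paragraph{The recent sources}
We have $u(t_1)=0$. On $[t_1,t_2]$ we use lemma \ref{smoothing} with $B=0$, then lemma \ref{para} and \eqref{pigeon}:
\[
\|u(t_2)\|_2\lesssim\Lambda N^{1/2}R^{-1/200}\mathcal E_j+R^{-9}.
\]
On $[t_2,t_0]$ we write the equation as
\[
(i\partial_t+\Delta-B\cdot\n)u=G_N+B\cdot\n h+B\cdot\n u_{old}.
\]
By \eqref{esth}, $\|w^{-1}B\cdot\n h\|_{L^2(I_0\times\R^3)}\lesssim\Lambda N^{1/2}R^{-1/20}$. Since $B$ is supported in $|y|\leq2R$, the last term is negligible by \eqref{estold}. Lemmas \ref{smoothing} and \ref{para} now give
\[
\|u\|_{S_N([t_2,t_0])}\lesssim\Lambda N^{1/2}(R^{-1/200}+N^{-1})\mathcal E_j+\Lambda R^{-1/20}.
\]
Adding the contributions of $h$ and $u_{old}$, we obtain
\begin{multline}\label{step}
\|P_Nz(t_0)\|_{L^2(|y|\leq3R)}+N^{1/2}\|wP_Nz\|_{L^2(t\in I_{j+1},\,|y|\leq3R)}\\
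\lesssim\Lambda\big(N^{1/2}R^{-\gamma}\mathcal E_j+R^{-1/20}\big).
\end{multline}

\paragraph{Closing the bound}
We divide \eqref{step} by $N^{1/2}$ and sum over the $O(\log R)$ dyadic numbers in $(M_{j+1},R^2]$. By the $H^1$ bound, the higher frequencies contribute $O(T_0^{1/2}R^{-2})$ to $\mathcal E_{j+1}$. Since $\Lambda=R^{\gamma/4}$, we get for $R$ large
\[
\mathcal E_{j+1}\leq R^{-\gamma/2}\mathcal E_j+R^{-1/25}.
\]
As $\mathcal E_0\leq R$ and $J\gamma/2=2$, it follows that $\mathcal E_J\lesssim R^{-1/25}$.

Now let $N$ be large, and choose $R=N^{1000k}$. Then $N=R^{3\gamma}>M_{J+1}$, and \eqref{step} with $j=J$ gives
\[
\|P_Nz(t_0)\|_{L^2(|y|\leq3R)}\lesssim R^{-1/30}\leq N^{-33k}.
\]
The function $P_Nz$ is reproduced by convolution with a Schwartz kernel at scale $1/N$. Hence $|P_Nz(t_0)|\lesssim N^{3/2-33k}$ for $|y|\leq2R$. For $|y|\geq2R$, \eqref{hyp} gives $|P_Nz(t_0)|\lesssim R^{-a}$. Both bounds are $O(N^{-32k})$. For bounded $N$ the estimate follows from \eqref{hyp}. This proves proposition \ref{high}.

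\subsection{The dispersive estimate}
By Bernstein's inequality and summation in $N$, theorem \ref{thunif} follows from
\begin{equation}\label{goal}
|P_Nz(t,x)|\lesssim N^{-k-2}r^{-1/2},\qquad r:=\la x-X(t)\ra .
\end{equation}
If $r\leq N^{50k}$ or if $r$ is bounded, this is a consequence of proposition \ref{high}. We therefore assume that $r$ is large and $r\geq N^{50k}$.

Let $\tau_0=r/(100KN)$, and let $\Omega$ be the ball of center $x$ and radius $r/2$. For $\tau\leq\min(t,\tau_0)$, this ball is at distance at least $r/4$ from $X(t-\tau)$, and \eqref{fast} applies to $K_N(\tau,x-x')$ for all $x'\notin\Omega$. We estimate each part of the formula
\[
P_Nz(t)=e^{it\Delta}P_Nz_0-i\int_0^te^{i\tau\Delta}P_NF(t-\tau)\,d\tau .
\]

\paragraph{The linear term}
If $t\geq\tau_0$, we use the second bound in \eqref{disp} and Bernstein's inequality. If $t\leq\tau_0$, we use $\|z_0\|_{L^2(\Omega)}\lesssim1/r$ and Bernstein's inequality, together with \eqref{fast} outside $\Omega$. In both cases the result is $O(N^{3/2}/r)$, which is sufficient.

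\paragraph{The times $\tau\geq\tau_0$}
We split $z=z^-+z^+$ at a frequency $M\sim N^{1/2}$. Since $F$ is cubic, we can place two factors in $L^2$ and get
\[
\|\n^nF(z^-)\|_1\lesssim M^n,\qquad\|F(z)-F(z^-)\|_1\lesssim\|z^+\|_{W^{1,\infty}}\lesssim M^{1-32k},
\]
where the last bound comes from proposition \ref{high}. Hence $\|P_NF\|_1\lesssim N^{-k-3}$. By \eqref{disp} these times contribute at most
\[
CN^{-k-3}\int_{\tau_0}^\infty\tau^{-3/2}d\tau\lesssim N^{-k-2}r^{-1/2}.
\]

\paragraph{The times $\tau\leq\tau_0$}
By \eqref{fast}, the part of $F$ outside $\Omega$ contributes $O(1/r)$. For the other part, \eqref{tail} gives $\|F\|_{L^{12/11}(\Omega)}\lesssim r^{-7a/6}\leq r^{-0.57}$. By \eqref{disp} and Bernstein's inequality, $e^{i\tau\Delta}P_N$ maps $L^{12/11}$ to $L^\infty$ with norm $O(N^3\la\tau\ra^{-5/4})$, which is integrable in $\tau$. The contribution is therefore bounded by a constant times
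\[
N^3r^{-0.57}\leq N^{3-3.5k}r^{-1/2}\leq N^{-k-2}r^{-1/2}.
\]
This proves \eqref{goal}, and with it theorem \ref{thunif}.

\section{Global existence and stability}\label{secstab}
\begin{theo}\label{thstab}
Assume $\cN'(\omega)<0$, and let $k\geq2$, $s=150k$, $D>0$. There exist $\ve_0,C>0$ with the following property. If $m_0\in\Sigma_D$ and $\ve:=d(m_0)\leq\ve_0$, then the solution of \eqref{LL} is global, and there are $C^1$ functions $X,\alpha$ such that for all $t\in\R$
\begin{gather*}
\|m(t)-\mathcal R_{\alpha(t)}Q(\cdot-X(t))\|_{H^1}+|\dot X(t)|+|\dot\alpha(t)+\omega|\leq C\ve,\\
\|m(t)-\mathcal R_{\alpha(t)}Q(\cdot-X(t))\|_{W^{k,\infty}}\leq C\ve^{2/(2k+5)}.
\end{gather*}
\end{theo}
The equation is invariant under $(t,m_2)\mapsto(-t,-m_2)$, so we only consider $t\geq0$. We first show that no singularity can form in a small $H^1$ neighbourhood of the orbit, whatever the sign of $\cN'$.
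\begin{prop}\label{noblowup}
Let $0<\omega<1$ and $D>0$. There exist $\eta_1,C>0$ such that, if $m_0\in\Sigma_D$, $T<T^*$ and $d(m(t))\leq\eta_1$ on $[0,T]$, then $|v(t)|_{k+1,1/2}\leq C$ on $[0,T]$.
\end{prop}

\paragraph{The bootstrap argument}
We multiply \eqref{current} by bounded truncations of $\la x\ra^2$ and integrate. This shows that $\|\la x\ra(m-e_3)\|_2$ is bounded on $[0,T]$. We also have $v\in C([0,T],L^2)$. By \eqref{interp}, the function $b(t):=|v(t)|_{2,a}$ is therefore finite and continuous.

For $\eta_1$ small, the $L^2$ norm of $m_0-e_3$ on the unit ball centered at $X(0)$ is bounded from below. Since $m_0\in\Sigma_D$, this forces $|X(0)|\lesssim1$. Then \eqref{interp} gives $b(0)\lesssim\eta_1^\kappa$.

Let $b_0=(1+\cos\theta(0))/2>0$, and assume that $b\leq b_0$ on $[0,T']\subset[0,T]$. Then $1+m_3\geq b_0$, so the stereographic variable $z$ is well defined. By \eqref{speed}, it satisfies the assumptions of theorem \ref{thunif} on $[0,T']$, with $K$ depending only on $\omega,k,D$. Going back to $m$, we find $|v|_{k+1,1/2}\leq C$ on $[0,T']$, with $C$ independent of $T'$ and $\eta_1$. By \eqref{interp},
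\[
b(t)\lesssim\|v(t)\|_2^\kappa\lesssim\eta_1^\kappa\qquad\text{on }[0,T'].
\]
For $\eta_1$ small this gives $b\leq b_0/2$. By continuity we can take $T'=T$, which proves proposition \ref{noblowup}.

\paragraph{End of proof}
Let $\eta\leq\eta_1$ be small, and assume that $d(m(t))\leq\eta$ on $[0,T]$. By proposition \ref{noblowup} and \eqref{GN}, $\|v\|_\infty$ is small with $\eta$. We apply lemma \ref{coercive} with $\zeta=\partial_\omega\theta$. This is allowed because $\la L_+\zeta,\zeta\ra=\cN'(\omega)<0$. We have $L_+\zeta=\sin\theta$, and by \eqref{frame}
\[
\cN(m)-\cN(Q)=-\int v_3=\la f,\sin\theta\ra+\frac12\int|v|^2\cos\theta .
\]
Evaluating this identity and \eqref{action} at $t=0$, we see that the conserved quantities satisfy $|\cN(m)-\cN(Q)|\lesssim\ve$ and $|\mathcal S(m)-\mathcal S(Q)|\lesssim\ve^2$. Hence
\[
\|v\|_{H^1}^2\lesssim\ve^2+\|v\|_2^4 .
\]
For $\eta$ small this gives $d(m(t))\leq C\ve$ on $[0,T]$. If $\ve_0$ is small compared to $\eta$, a continuity argument extends this bound to $[0,T^*)$. By proposition \ref{noblowup}, $\|\n m\|_\infty$ is then bounded on $[0,T^*)$, so $T^*=\infty$ by theorem \ref{locWP}. The remaining estimates of theorem \ref{thstab} follow from \eqref{speed} and \eqref{GN}.

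\begin{rmq}
The perturbation has to be small only in $H^1$, with a threshold that depends on its size $D$ in the stronger norm. We do not claim that $\|m(t)-e_3\|_{H^s}$ stays bounded, nor that the solution converges to a droplet.
\end{rmq}

\section{Instability}\label{secinstab}
Proposition \ref{noblowup} also allows us to run a Lyapunov argument in the manner of Shatah and Strauss \cite{SS}. It shows that the solution leaves the neighbourhood of the orbit while it is still smooth.
\begin{theo}\label{thinstab}
Assume $\cN'(\omega)>0$. There exists $\eta>0$ such that, for every $\sigma\neq1$ close enough to $1$, the solution with initial data $Q(\sigma x)$ satisfies $d(m(t))=\eta$ at some time $t<T^*$.
\end{theo}
\begin{proof}
These data belong to a fixed set $\Sigma_D$ and tend to $Q$ as $\sigma\to1$. By scaling and Pohozaev's identity,
\[
\mathcal S(Q(\sigma\,\cdot))=\Big(\frac1{2\sigma}-\frac1{6\sigma^3}\Big)\|\n\theta\|_2^2 .
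\]
So $\mu:=\mathcal S(Q)-\mathcal S(m_0)>0$.

Let $\zeta=x\cdot\n\theta-c_0\partial_\omega\theta$, with $c_0=\la x\cdot\n\theta,\sin\theta\ra/\cN'(\omega)$. This function belongs to every Sobolev space. By proposition \ref{propprofile},
\[
\la\zeta,\sin\theta\ra=0,\qquad\la L_+\zeta,\zeta\ra=\la L_+(x\cdot\n\theta),x\cdot\n\theta\ra-c_0^2\,\cN'(\omega)<0 .
\]
Suppose that $d(m(t))<\eta$ on $[0,T^*)$, where $\eta$ is small and independent of $\sigma$. By proposition \ref{noblowup}, $T^*=\infty$ and $\|v\|_\infty$ is small. Lemma \ref{coercive} shows that $P(t)=\la f,L_+\zeta\ra$ satisfies
\begin{equation}\label{lowerP}
P^2\gtrsim\mu+\|v\|_{H^1}^2 .
\end{equation}
In particular $P$ has a constant sign.

We now test \eqref{eqv} against $\zeta e_2$. This field is orthogonal to $\partial_jQ$ and to $e_3\times Q=\sin\theta\,e_2$. Using \eqref{speed} and \eqref{frame}, we get
\[
\frac d{dt}\la g,\zeta\ra=-\la\cL v,\zeta e_\theta\ra+O(\|v\|_{H^1}^2)=-P+O(\|v\|_{H^1}^2).
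\]
By \eqref{lowerP} the error is $O(\eta|P|)$, and $|P|\gtrsim\sqrt\mu$. Hence $|\la g,\zeta\ra|\to\infty$, which contradicts $\|v\|_2\lesssim\eta$.
\end{proof}
\begin{rmq}
Theorem \ref{maintheo} is the combination of theorems \ref{thstab} and \ref{thinstab} with proposition \ref{propprofile}. The finitely many frequencies where $\cN'=0$ are not covered.
\end{rmq}

\appendix
\section{The profile equation}\label{app}
We prove proposition \ref{propprofile}.

\paragraph{Existence and uniqueness}
We use the following result of Lewin and Rota Nodari \cite[Theorem 1]{LRN}. Let $\psi\in C^1([0,x_2])$ vanish at $0<x_1<x_2$ and at $0$, be negative on $(0,x_1)$ and positive on $(x_1,x_2)$, with $\psi'(0)<0<\psi'(x_1)$ and $\psi'(x_2)\leq0$. Assume that for each $c>1$ the function $x\psi'(x)-c\psi(x)$ has exactly one zero in $(0,x_2)$, and that this zero lies in $(x_1,x_2)$. Then $\Delta\theta+\psi(\theta)=0$ has at most one decaying radial solution with $0<\theta<x_2$, and the kernel of $\Delta+\psi'(\theta)$ is spanned by the $\partial_j\theta$. A decreasing and exponentially decaying solution exists if $\int_0^{x_2}\psi>0$, by \cite{BL}.

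Here $\psi(x)=\sin x\,(\omega-\cos x)$, $x_1=\arccos\omega$, $x_2=\pi$ and $\int_0^\pi\psi=2\omega$. We have
\[
\frac{x\psi'(x)}{\psi(x)}=x\cot x+x\cot\frac x2\cdot\frac{1-\cos x}{\omega-\cos x}.
\]
This is smaller than $1$ on $(0,x_1)$. On $(x_1,\pi)$ the last term is a product of two positive decreasing functions, so the sum decreases strictly from $+\infty$ to $-\infty$. All the assumptions are thus satisfied.

Direct computations give
\begin{equation}\label{ident}
L_-\sin\theta=0,\qquad L_+\sin\theta=(|\n\theta|^2-\sin^2\theta)\sin\theta,\qquad L_+(x\cdot\n\theta)=-2\Delta\theta .
\end{equation}
Since $\sin\theta>0$, the first identity proves the claim on $L_-$. The last one gives $\la L_+(x\cdot\n\theta),x\cdot\n\theta\ra=-\|\n\theta\|_2^2$.

\paragraph{Dependence on $\omega$}
The operator $L_+$ is invertible on radial functions. The implicit function theorem therefore gives, near each $\omega_0$, an analytic branch of radial $H^2$ solutions. Each of them is a zero mode of $-\Delta-\psi(\theta)/\theta$. At $\omega_0$, zero is the simple and isolated bottom of the spectrum of this operator. For nearby $\omega$ the zero mode is thus still the ground state, so $\theta>0$. We also have $\theta<\pi$ by continuity, and by uniqueness the branch is $\theta_\omega$. Differentiating \eqref{profile} in $\omega$ completes the proof of item 2.

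\paragraph{The limit $\omega\to0$}
In the radial variable $r$, the quantity $\theta'^2-\sin^2\theta+2\omega(1-\cos\theta)$ decreases to $0$, and it is at most $4\omega$ at $r=0$. Hence
\begin{equation}\label{wall}
|\theta'^2-\sin^2\theta|\leq4\omega,\qquad1+\cos\theta(0)\leq2\omega .
\end{equation}
In particular $|\theta'+\sin\theta|\leq2\sqrt\omega$. Define $r_\omega$ by $\theta(r_\omega)=\pi/2$. By Gronwall's lemma, $\theta(r)-2\arctan e^{r_\omega-r}\to0$ uniformly for $|r-r_\omega|$ bounded. By monotonicity the convergence is uniform on $r\geq0$.

On radial functions, $L_+$ is unitarily equivalent to a Dirichlet operator on $(0,\infty)$ of the form
\[
-\partial_r^2+1-2\operatorname{sech}^2(r-r_\omega)+o_{L^\infty}(1).
\]
On the line, $-\partial_r^2+1-2\operatorname{sech}^2$ has spectrum $\{0\}\cup[1,\infty)$, and $0$ is simple. By the min-max principle, for small $\omega$ the radial spectrum of $L_+$ below $1/2$ consists of at most one simple eigenvalue. Since the form of $L_+$ is negative on $x\cdot\n\theta$, there is exactly one such eigenvalue $-\nu$, and $\nu>0$.

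Write $\sin\theta/\|\sin\theta\|_2=\varphi+\varphi^\perp$, where $\varphi$ is the projection on the corresponding eigenspace. By \eqref{ident} and \eqref{wall}, we have $\nu\|\varphi\|_2\leq4\omega$ and $\|\varphi^\perp\|_2\leq8\omega$. So for small $\omega$
\[
\frac{\cN'(\omega)}{\|\sin\theta\|_2^2}=\frac{\la L_+^{-1}\sin\theta,\sin\theta\ra}{\|\sin\theta\|_2^2}\leq-\frac{\|\varphi\|_2^2}\nu+2\|\varphi^\perp\|_2^2<0 .
\]

\paragraph{The Morse index}
On radial functions, $L_+$ is invertible and depends continuously on $\omega$. Its number of negative eigenvalues is therefore constant, and it equals $1$ by the previous paragraph. On spherical harmonics of degree one, $L_+$ has the zero mode $\theta'$, which does not change sign. So $L_+$ is nonnegative on all harmonics of degree at least one. This proves item 1.

\paragraph{The limit $\omega\to1$}
Set $\mu=1-\omega$ and $\theta(x)=\sqrt\mu\,u(\sqrt\mu\,x)$. The equation for $u$ is analytic in $(\mu,u)$, and at $\mu=0$ it reduces to $-\Delta u+u-u^3/2=0$. The positive radial solution of this equation is nondegenerate \cite{Kw}. As above, it continues into a branch of positive solutions, which gives $\theta_\omega$ by uniqueness. Thus $\cN(\omega)=\mu^{-1/2}n(\mu)$, with $n$ analytic near $0$ and $n(0)>0$. It follows that $\cN'>0$ near $\omega=1$.

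The analytic function $\cN'$ does not vanish near either end of $(0,1)$, so it has finitely many zeros. This proves item 3.

\end{document}
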